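# Multi-pass streaming algorithms for constraint satisfaction problems are query algorithms

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a general lifting theorem from query complexity to multi-pass streaming, with no loss in the exponent. Fix a finite constraint satisfaction problem and $\eta>0$. A $p$-pass, $S$-space algorithm for estimating the value of bounded-degree instances of size $n^{1+\eta}$ yields a query algorithm for instances of size $n$. The query algorithm makes $O(pS)$ queries in $O(p)$ rounds, and its additive error is larger by an arbitrarily small constant. The converse simulation is easy, so with $n^{o(1)}$ passes the two models have the same complexity exponents. In particular, every query lower bound for such a problem is a streaming lower bound, whatever its hard instances look like.

## 1 Introduction

There are two standard ways to estimate the value of a constraint satisfaction problem (CSP) when the instance is too large to store. A *streaming algorithm* reads all the constraints, perhaps several times, but remembers little about them. A *query algorithm* remembers everything it reads, but reads only the constraints on a few variables of its choice.

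The streaming model looks much stronger. One pass can answer a whole batch of queries, and it can also compute hashes, parities and sketches of the entire input. Yet the known multi-pass lower bounds for CSPs keep arriving at thresholds first found for query algorithms. This leads to our main question:

> *For approximating CSPs, can a multi-pass streaming algorithm do anything essentially better than use each pass to answer a batch of queries?*

We show that it cannot.

### 1.1 Summary of prior work

The single-pass theory began with lower bounds for Max-Cut [KKS15, KK19] and the sketching dichotomy of [CGSV24]. Singer's thesis [Sin22] develops this theory and highlights two comparisons between models: streaming versus sketching, and one pass versus many. Its last open problem asks for multi-pass lower bounds. The limit of single-pass sublinear-space algorithms is now known to be the basic linear program (LP) [FMW26, STV26, ABF26].

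Fei, Minzer and Wang proved the multi-pass bound requested in the thesis [FMW25a] and extended it to all CSPs [FMW25b]. Their strongest results [FMW26] are as follows.

- Beating the basic LP in $p$ passes requires space $\max\{\Omega(\sqrt n/p),\ n2^{-O(p)}\}$.
- Certain gap problems, such as those for predicates supporting pairwise independence, require space $\Omega(n/p)$.

These results parallel the $\Omega(\sqrt n)$ query bound of Yoshida [Yos11] and the $\Omega(n)$ query bounds of [BOT02, Fei25], in the bounded-degree model of [GR02]. Algorithms have followed the same pattern. For example, the bipartiteness tester of [FR26] gives a streaming algorithm with an optimal number of passes.

Both [Fei25] and [FMW26] describe the connection between the models as "phenomenological". The streaming bounds are proved by analyzing particular random instances, and they do not use the query bounds as black boxes. Black-box lifting theorems do exist in communication complexity [RM99, GPW17], but they compose the problem with a gadget, which in general destroys an approximation gap.

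### 1.2 Contributions and outline

Let $\mathcal F$ be a finite family of $k$-ary predicates over a finite alphabet. The problem $(\beta,\gamma)$-Max-CSP$(\mathcal F)$ is to distinguish instances of value at most $\beta$ from those of value at least $\gamma$. An instance on $n$ variables is *$(\Delta,\alpha)$-bounded* if every variable is in at most $\Delta$ constraints and there are at least $\alpha n$ constraints.

**Theorem 1.1 (Lifting).** *Fix $\mathcal F$, $\Delta$, thresholds $\beta<\gamma$, and $\alpha,\epsilon,\eta\in(0,1)$. Let $m=\lceil n^\eta\rceil$. Suppose $(\beta,\gamma)$-Max-CSP$(\mathcal F)$ has a $p$-pass, $S$-space streaming algorithm on $(\Delta,\alpha/8)$-bounded instances with $4mn$ variables. Then $(\beta-\epsilon,\gamma+\epsilon)$-Max-CSP$(\mathcal F)$ has a query algorithm on $(\Delta,\alpha)$-bounded instances with $n$ variables which makes $O(pS)$ queries in $O(p)$ rounds. The implied constants do not depend on $n$, $p$ or $S$.*

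**The two models have the same exponents.** Choose one of the growth rates $O(1)$, $O(\log n)$, $\mathrm{polylog}\,n$ or $n^{o(1)}$. Let $\mathsf s(\beta,\gamma)$ be the infimum of those $a$ such that, for all $\Delta$ and $\alpha$, the gap problem on $(\Delta,\alpha)$-bounded instances can be solved with that many passes and $O(n^a)$ space. Define $\mathsf q(\beta,\gamma)$ in the same way, with rounds and queries in place of passes and space.

**Corollary 1.2.** *For every $\mathcal F$, every $\beta<\gamma$ and every $\epsilon>0$,*
$$\mathsf q(\beta-\epsilon,\gamma+\epsilon)\ \le\ \mathsf s(\beta,\gamma)\ \le\ \mathsf q(\beta,\gamma).$$
*Hence $\mathsf s=\mathsf q$ at all but countably many points of each line $\{(\beta-x,\gamma+x)\}$.*

**Every query lower bound lifts.** This holds for any number of passes.

**Corollary 1.3.** *Suppose that, for some $\Delta$ and $\alpha$, $(\beta,\gamma)$-Max-CSP$(\mathcal F)$ requires $\Omega(n^a)$ queries on $(\Delta,\alpha)$-bounded instances. Then for all sufficiently small $\epsilon,\eta>0$, every $p$-pass, $S$-space algorithm for $(\beta+\epsilon,\gamma-\epsilon)$-Max-CSP$(\mathcal F)$ has $pS=\Omega(n^{a-\eta})$.*

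As an illustration, Chiplunkar, Kapralov, Khanna, Mousavifar and Peres [CKK+18] show that distinguishing Max-Cut value $1-\epsilon$ from $\frac12+\epsilon$ in bounded-degree graphs takes $n^{1/2+\delta}$ queries, for some $\delta=\delta(\epsilon)>0$. Corollary 1.3 gives a bound of the same form on $pS$ for every nontrivial approximation of Max-Cut.

**Sketching is as good as streaming.** The simulating algorithm has a very restricted form, which gives the following.

**Corollary 1.4.** *Under the hypothesis of Theorem 1.1, the problem in its conclusion has an $O(p)$-pass algorithm using $O(pS\log n)$ space. In each pass this algorithm maintains a linear sketch, so it also works when constraints may be deleted.*

Section 2 contains preliminaries. Section 3 constructs the simulation and proves the results above, assuming two lemmas. Sections 4 and 5 prove those lemmas, and Section 6 discusses limitations and open problems.

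## 2 Preliminaries

The letter $C$ and the notation $O(\cdot)$ stand for constants independent of $n,p,S$. The value of $C$ may change from line to line. We take $n$ to be sufficiently large, since otherwise the whole input can be queried.

### 2.1 Streaming and query algorithms

A constraint applies a predicate of $\mathcal F$ to $k\ge2$ distinct variables. Repeated constraints are allowed. The value of an instance is the largest fraction of its constraints that can be satisfied simultaneously.

A streaming algorithm makes $p$ passes over the constraints in a fixed, adversarial order and keeps $S\ge1$ bits. A query names a variable and returns all constraints containing it. Queries in the same round are made simultaneously. As in [Sin22], a randomized algorithm is a distribution over deterministic algorithms, it must succeed with probability $2/3$, and its computation is unrestricted.

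**Proposition 2.1.** *On instances of degree at most $\Delta$, an algorithm making $Q$ queries in $p$ rounds can be run in $p$ passes and $O(Q\log n)$ space, using a linear sketch in each pass.*

*Proof.* Number the possible constraints by nonzero residues modulo a prime of size $\mathrm{poly}(n)$. For each variable queried in the current round, maintain the first $\Delta$ power sums of the constraints containing it. By Newton's identities these determine the answer. Store all answers. ∎

### 2.2 Graphs and subgraph counts

An *edge* is an ordered $k$-tuple of distinct vertices with a color in $[K]$. Each color will correspond to one predicate. A *graph* is a finite set of vertices with a set of edges satisfying two conditions:

- Every vertex is in at most $\Delta$ edges.
- Two distinct edges have different colors if they meet each other or meet a common edge.

Deleting edges preserves both conditions. An edge is *isolated* if it meets no other edge.

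A *chain* is a sequence of edges in which consecutive edges meet. The distance between two vertices is the least number of edges in a chain joining them. For a vertex set $H$, let $B_\ell(H)$ be the set of edges lying in a chain of at most $\ell$ edges whose first edge meets $H$.

A constant $R$ will be fixed in §3.2. Put
$$r=R+1,\qquad R'=(k\Delta)^{R+2},\qquad B(H)=B_r(H).$$
We call $B(x)$, rooted at $x$, the *ball* of the vertex $x$. It has at most $R'$ edges.

Let $\mathcal C$ be the finite set of isomorphism types of connected graphs with between $1$ and $R'$ edges. The vector $s(\Gamma)\in\mathbb Z^{\mathcal C}$ counts the edge subsets of $\Gamma$ of each type. For $\nu\in\mathbb Z_{\ge0}^{\mathcal C}$, the *reservoir* $\mathrm{Res}(\nu)$ is the graph with $\nu_\tau$ components of each type $\tau$.

**Fact 2.2.**

1. *$s(\mathrm{Res}(\nu))=A\nu$ for a fixed integer matrix $A$ with an integer inverse.*
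2. *For each nonempty rooted type $\tau$, the vector $s(\Gamma)$ determines the number of vertices of $\Gamma$ whose ball has type $\tau$.*

*Proof.* If types are ordered by their number of edges, $A$ is triangular with ones on the diagonal. This proves (1).

For (2), count the pairs $(x,F)$ with $F\subseteq B(x)$ and $(F,x)\cong\tau$. The result is a fixed multiple of an entry of $s(\Gamma)$. It also equals the sum, over ball types $\tau'$, of the number of vertices of type $\tau'$ times the number of rooted copies of $\tau$ in $\tau'$. This linear system is again triangular with ones on the diagonal. ∎

The next lemma is a rooted form of a standard counting argument [Koc81]. Patel and Regts [PR17] use the same principle to compute low-order terms of graph polynomials.

Fix a set $Z$ of *boundary* vertices. Two edge sets have the same *$Z$-type* if some isomorphism between them fixes the vertices in $Z$ and maps the other vertices outside $Z$. The *pieces* of an edge set are its classes under connectivity through vertices outside $Z$.

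**Lemma 2.3.** *Suppose two edge sets contain equally many copies of every $Z$-type that has one piece and at most $R$ edges. Then they contain equally many copies of every $Z$-type with at most $R$ edges.*

*Proof.* Induct on the number of pieces. For a type with pieces $P_1,\dots,P_h$, the product of the counts of the $P_i$ is the number of tuples of copies. Group these tuples by the type of their union. The union either has the type in question or has fewer than $h$ pieces and at most $R$ edges. The number of tuples with a given union depends only on its type, and it is positive for the type in question. We can therefore solve for the desired count. ∎

### 2.3 Finite differences and Fourier weight

For a function $f$ on sets, and disjoint sets $U$ and $W$, write
$$\nabla_Uf(W)=\sum_{U_0\subseteq U}(-1)^{|U\setminus U_0|}f(W\cup U_0).$$

**Lemma 2.4 (Taylor's formula).** *If $\mathcal T$ is a finite ordered set and $D\ge1$, then*
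$$f(\mathcal T)-f(\emptyset)=\sum_{1\le|U|<D}\nabla_Uf(\emptyset)+\sum_{|U|=D}\nabla_Uf(\mathcal T_{<\min U}),$$
*where $U$ ranges over subsets of $\mathcal T$.*

*Proof.* Möbius inversion gives $f(\mathcal T)=\sum_W\nabla_Wf(\emptyset)$. Group the sets $W$ of size at least $D$ according to their $D$ largest elements. ∎

We also need a biased version of the level-$u$ inequality that underlies [GKK+08, KKS15]. Fix $\xi\in(0,1)$. Let $w_e$ be independent random variables, equal to $1$ with probability $1-\xi$ and to $-(1-\xi)/\xi$ otherwise. Put $w_F=\prod_{e\in F}w_e$.

**Lemma 2.5.** *Let $\phi$ be a $[0,1]$-valued function of the $w_e$ with $\mathbb E\phi\ge2^{-L}$, and let $a(F)=\mathbb E[\phi w_F]/\mathbb E\phi$. For every $F_0$ and every $1\le u\le L/2$,*
$$\sum_{|J|=u,\ J\cap F_0=\emptyset}a(F_0\cup J)^2\le C^{|F_0|+u}(L/u)^u .$$

*Proof.* Let $\Sigma$ be the left side and let $P=\sum_Ja(F_0\cup J)w_J$. Hypercontractivity for biased bits [OD14, Ch. 10] gives $\|P\|_q\le(Cq)^{u/2}\sqrt\Sigma$ for all $q\ge2$. By Hölder's inequality,
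$$\Sigma=\frac{\mathbb E[\phi\, w_{F_0}P]}{\mathbb E\phi}\le\xi^{-|F_0|}\,2^{L/q}\,\|P\|_q .$$
Take $q=L/u$. ∎

## 3 The simulation

### 3.1 Proof outline

We run the streaming algorithm on many copies of the input together with a small reservoir, after renaming the variables at random and deleting a few constraints. The usual reduction turns it into a communication protocol with one player for each color.

As in [GPW17, FMW25b], we separate a small structured part of what the protocol has learned. Our criterion for this is different. An edge is *heavy* if the transcript makes its player unusually confident that the edge escaped deletion. Only $O(pS)$ edges ever become heavy, and the query algorithm explores around them.

The main task is to show that the rest of the input matters only through its counts of small subgraphs. An edge whose neighbors are not heavy is cut off from them with constant probability, even conditioned on the transcript. It is then interchangeable with a huge number of reservoir edges, so the protocol can say little about it. This makes derivatives of all orders small away from the heavy edges. Taylor's formula then lets us replace the unexplored part of the input by a graph known to the query algorithm.

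### 3.2 Padding the instance

Fix the parameters in this order:
$$K_0=\Big\lceil\frac{1000(k\Delta)^2}{\epsilon}\Big\rceil,\quad K=K_0|\mathcal F|,\quad \xi=\frac{\epsilon}{2000},$$
$$\lambda=(\xi/2)^{k\Delta},\quad \theta=\frac{\eta\lambda}{16K},\quad R=\lceil10/\theta\rceil .$$
Let $\mu=\lfloor\alpha'mn\rfloor$. Here $\alpha'>0$ is a constant small enough that $\mathrm{Res}(2\mu\mathbf 1)$ has at most $\epsilon\alpha mn/10$ edges and at most $mn$ vertices.

Put $c=pK(S+1)$. We may assume $c\le n$, since otherwise we query every variable.

**Construction 3.1.** Let $\Psi$ be the input instance.

1. *Color.* Give each constraint an independent uniform label in $[K_0]$. Its color is the pair (label, predicate). Delete every constraint that shares its label with another constraint which it meets, or with which it has a common neighbor. The result is a graph $G$. A query to $G$ costs $O(1)$ queries to $\Psi$ in $O(1)$ rounds.

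2. *Estimate.* Explore constant-radius neighborhoods of $bc$ random vertices, where $b$ is a large constant. By Chebyshev's inequality, with probability $0.99$ this gives an integer vector $\hat s$ with
$$\|\hat s-s(G)\|_\infty\le\sigma:=Cn/\sqrt{bc},$$
where $C$ does not depend on $b$. We assume from now on that this holds. Let $\tilde G$ be the first graph on $n$ vertices, in some fixed order, with $\|s(\tilde G)-\hat s\|_\infty\le\sigma$.

3. *Pad.* Put
$$\nu=\mu\mathbf 1+mA^{-1}(\hat s-s(G)),\qquad G^*=mG\sqcup\mathrm{Res}(\nu),$$
where $mG$ denotes $m$ disjoint copies of $G$. For large $b$,
$$\|\nu-\mu\mathbf1\|_\infty=O(\mu/\sqrt{bc})\le\mu/100. \tag{1}$$

The query algorithm does not know $\nu$. It does know the counts of $G^*$ exactly:
$$s(G^*)=s^*:=m\hat s+A\mu\mathbf1 .$$

Now let $\Gamma$ be any graph with at most $4mn$ vertices, and consider the following experiment. Choose a uniform injection $\pi:V(\Gamma)\to[4mn]$, whose values we call *names*. Let $z_j$ be the set of named edges of color $j$. Delete each edge of $z_j$ independently with probability $\xi$ to get $z'_j$. Do the same to $z'_j$ to get $y_j$. Finally, run the streaming algorithm on $y_1,\dots,y_K$, listing each set in a fixed order.

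**Lemma 3.2.** *For $\Gamma=G^*$, with probability at least $0.98$, the instance $y$ is $(\Delta,\alpha/8)$-bounded and its value is within $\epsilon$ of the value of $\Psi$.*

*Proof.* Coloring and the two deletion stages each lose a fraction at most $\epsilon/1000$ of the constraints in expectation, counting the two deletion stages together. By Markov's inequality, each loses at most $\epsilon/10$, except with probability $0.01$. Taking disjoint copies preserves the value. The reservoir adds at most $\epsilon/10$ times the number of constraints in $m$ copies of $\Psi$. These three changes move the value by less than $\epsilon$ and leave at least $\alpha mn/2$ constraints. ∎

### 3.3 Heavy edges and views

Fix the random string of the streaming algorithm. We obtain a deterministic protocol in which player $j$ holds $y_j$. It has $pK$ *messages* of $S+1$ bits each, the order of the speakers is fixed, and its last bit is the answer. Let $M_t$ denote the first $t$ bits.

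An edge $e$ is *light at time $t$* if
$$\Pr[e\notin y\mid\pi,z',M_t]\ge\xi/2,$$
and is *heavy* otherwise. Edges missing from $z'$ are light, and all edges are light at time $0$.

A transcript specifies a combinatorial rectangle, so $y_1,\dots,y_K$ are independent given $(\pi,z',M_t)$. It follows that the heavy edges of color $j$ are determined by $z'_j$ and $M_t$. They change only when player $j$ speaks.

**Definition 3.3 (Revealing process).** Let $N=\lceil200c/\xi^2\rceil$. For $t=1,\dots,c$, perform the following steps.

- *Bit step.* Reveal bit $t$ and the list of the speaker's named edges that have just become heavy for the first time. If more than $N$ edges have now been listed in total, abort.
- *Position steps.* Take the names in this list that have not yet been treated, one at a time, and reveal the vertex of $\Gamma$ carrying each name. These vertices are called *roots*. Pad with trivial steps so that there are $kN$ position steps.

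A *view* $v$ is a history of this process up to some step, in which no abort has occurred. We write $\Pr_\Gamma(v)$ for its probability.

There are $O(n^2)$ steps and $2^{O(n\log n)}$ views. The number $\Pr_\Gamma(v)$ is unchanged by isomorphisms of $\Gamma$ that fix the roots. It is also unchanged by adding or removing non-root vertices that lie in no edge.

**Lemma 3.4.** *The process aborts with probability at most $0.01$.*

*Proof.* Condition on $\pi$ and $z'$. For $e\in z'$, the sequence $q_t(e)=\Pr[e\notin y\mid M_t]$ is a martingale starting at $\xi$. By Kolmogorov's maximal inequality, $e$ ever becomes heavy with probability at most $4\xi^{-2}\,\mathbb E(q_c(e)-\xi)^2$.

The deletions are independent a priori. Pinsker's inequality and the superadditivity of relative entropy therefore give
$$2\sum_e\mathbb E(q_c(e)-\xi)^2\le I(y;M_c)\le c .$$
So the expected number of listed edges is at most $2c/\xi^2$. Apply Markov's inequality. ∎

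Let $v$ be a view whose root set $H$ consists of non-isolated vertices of $G^*$. Its *model* is the graph
$$G^v=B(H)\ \sqcup\ m\tilde G\ \sqcup\ \mathrm{Res}(\nu^v).$$
The ball $B(H)$ is taken in $G^*$, and $\nu^v$ is the unique vector for which $s(G^v)=s^*$. We have $\nu^v=\mu\mathbf1+O(m\sigma+n)$, so its entries lie in $[\mu/2,2\mu]$. The model can be built by anyone who knows the rooted graph $B(H)$.

The simulation rests on two lemmas.

**Lemma 3.5 (Locality).** *For every step of the process, summing over these views at that step,*
$$\sum_v\big|\Pr\nolimits_{G^*}(v)-\Pr\nolimits_{G^v}(v)\big|\le n^{-5}.$$

Call an edge *free* if it is listed during some message and none of its vertices was a root when that message began. A set of edges is *linked* if it is connected when edges at distance at most $2r$ are regarded as adjacent.

**Lemma 3.6 (No long chains).** *There is a constant $T$ such that, with probability $1-o(1)$, the process on $G^*$ either aborts or lists no linked set of $T$ free edges in any single message.*

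### 3.4 Proving Theorem 1.1

*Proof.* We first describe an ideal simulator with access to $G^*$, and then implement it.

**The ideal simulator.** Put $\tilde P(v)=\Pr_{G^v}(v)$. From a view $v$, move to a one-step extension $v'$ with probability proportional to $\tilde P(v')$. Fail if all these weights vanish. At the end, output the last bit.

For fixed $v$, let $P$ and $\tilde P$ denote the vectors of true and model weights of its extensions. Rescaling $\tilde P$ to have the same sum as $P$ moves it by at most $\|P-\tilde P\|_1$. So, under an optimal step-by-step coupling, the probability that the simulator first departs from the true process at a given step is at most the probability of aborting there plus the sum in Lemma 3.5. By Lemma 3.4, the two processes agree throughout, without aborting, with probability at least $0.99-o(1)$.

**Sampling a step.** In a bit step the roots do not change, so all weights are computed from $B(H)$.

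In a position step we must choose a vertex $x$. Call $x$ *near* if it is within distance $2r$ of $H$, and *far* otherwise. The near vertices and their balls can be read from $B_{3r}(H)$. For far $x$, the set $B(H\cup\{x\})$ is the disjoint union of $B(H)$ and $B(x)$, so the weight of $x$ depends only on the type of its ball.

By Fact 2.2, we know exactly how many far vertices have each type. We can therefore choose, with the correct probabilities, either a particular near vertex or a type $\tau$. In the second case we need a uniform far vertex of type $\tau$.

Every nonempty ball is itself a member of $\mathcal C$. Hence the reservoir contains at least $\mu/2$ far vertices of type $\tau$, which is a constant fraction of $V(G^*)$. We draw a *pool* of $O(N)$ independent uniform vertices at the start, and scan forward in it whenever a far vertex is needed. By Markov's inequality, the pool runs out with probability at most $0.01$.

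**Rounds.** Let $\ell=2rkT+3r+1$. Explore to radius $\ell$ around the pool at the start, and around all roots at the beginning of each message. This takes $O(p)$ rounds and $O(N)=O(c)$ queries in total.

We claim that, outside the bad event of Lemma 3.6, no other queries are needed. Start at a root chosen during the current message. If it was near, step to an earlier root within distance $2r$, and continue in this way. Stop on reaching a pool vertex, an old root, or a vertex of a listed edge that contains an old root. The vertices passed before stopping are distinct and lie on a linked set of free edges, so there are fewer than $kT$ of them. Thus each new root is within distance $2rkT+1$ of the pool or of an old root. Its neighborhood of radius $3r$ has therefore already been explored.

**The unknown multiplicities.** We cannot sample from $G^*$ exactly, because $\nu$ is unknown. We draw the pool from $mG\sqcup\mathrm{Res}(\mu\mathbf1)$ instead, and continue to use $s^*$ in all computations.

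Reservoir components of the same type are interchangeable. So each draw has one of three kinds of outcome:

- a given vertex of $mG$;
- a given vertex of a reservoir component seen earlier;
- a given position in a new component of a given type.

Only $O(n)=o(\mu)$ components are ever seen. By (1), the conditional probability of each outcome changes by a factor $1\pm O(1/\sqrt{bc})$. Each draw thus contributes relative entropy $O(1/(bc))$. There are $O(c)$ draws, with a constant independent of $b$. For large $b$, the two pools are within total variation distance $0.01$.

Adding the failure probabilities, including those of step 2 and Lemma 3.2, the algorithm is correct with probability at least $2/3-0.07-o(1)$. A constant number of parallel repetitions restores success probability $2/3$. ∎

*Proof of Corollaries 1.2–1.4.* Proposition 2.1 gives $\mathsf s\le\mathsf q$. In the other direction, Theorem 1.1 turns space exponent $a$ into query exponent at most $a(1+\eta)$, for every $\eta>0$, and it preserves each of the four growth rates. A monotone function has only countably many discontinuities. This proves Corollary 1.2.

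For Corollary 1.3, apply Theorem 1.1 with the largest $n_0$ satisfying $4\lceil n_0^\eta\rceil n_0\le n$. This gives $pS=\Omega(n_0^a)=\Omega(n^{a-\eta})$. Corollary 1.4 combines Theorem 1.1 with Proposition 2.1. ∎

## 4 The exchange argument: Proving Lemma 3.6

Call a graph *admissible* if it has at most $4mn$ vertices and at least $\mu/2$ isolated edges of every color. The graph $G^*$ is admissible. The following lemma is used for both Lemma 3.5 and Lemma 3.6.

**Lemma 4.1 (Exchange).** *Let $\Gamma$ be admissible, and let $F$ be a nonempty set of at most $n^{1+\eta/4}$ edges of color $j$. Put $u=\lceil\lambda|F|/2\rceil$. Let $I$ be the set of isolated edges of color $j$ outside $F$, so that $|I|\ge\mu/3$.*

*Let $\mathcal L$ be the event that every edge outside $F$ which meets $F$ is light at time $t$. Let $\Phi$ be a nonnegative function on sets of named edges that is determined by $(z_j,z'_j,M_t)$. Then*
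$$\mathbb E\big[\mathbf1_{\mathcal L}\,\Phi(\pi F)\big]\le\frac2\lambda\sum_{J\subseteq F,\ |J|=u}\mathbb E\Big[\operatorname*{avg}_{J'\subseteq J\cup I,\ |J'|=u}\Phi\big(\pi((F\setminus J)\cup J')\big)\Big].$$

*Proof.* Say that $e\in F$ is *cut off* if every other edge meeting it is absent from $y$. Condition on $(\pi,z',M_t)$. This determines both $\mathcal L$ and $\Phi(\pi F)$.

The at most $k\Delta$ edges meeting $e$ have distinct colors, so their absences are conditionally independent. On $\mathcal L$, each $e\in F$ is therefore cut off with conditional probability at least $\lambda$. The fraction of edges of $F$ that are cut off lies in $[0,1]$ and has mean at least $\lambda$. So it is at least $\lambda/2$ with probability at least $\lambda/2$.

Let $\mathcal E_J$ be the event that every edge of $J$ is cut off. We have shown that
$$\mathbb E[\mathbf1_{\mathcal L}\Phi(\pi F)]\le\frac2\lambda\sum_{|J|=u}\mathbb E[\mathbf1_{\mathcal E_J}\Phi(\pi F)].$$

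Fix $J$. The edges of $J\cup I$ are pairwise disjoint. Permute among them their tuples of names, each tuple together with the outcomes of its two deletion trials. This preserves the probability measure and the event $\mathcal E_J$. It also preserves the sets $z_j$, $z'_j$ and $\pi(F\setminus J)$.

On $\mathcal E_J$, no other surviving edge uses any of the permuted names. So $y$ is preserved, and hence so are $M_t$ and the function $\Phi$. Under a uniform permutation, $\pi J$ becomes a uniform $u$-subset of $\pi(J\cup I)$. Average over permutations and drop the indicator. ∎

*Proof of Lemma 3.6.* Fix a message, sent by player $j$ and ending at time $t$. Fix also a set $F$ of $T$ edges of color $j$. Suppose that the process never aborts, and that all edges of $F$ are listed as free edges in this message.

An edge outside $F$ that meets $F$ was not listed before the message, since otherwise a vertex of $F$ would have been a root. So it was light when the message began. Its color is not $j$, so it is still light at time $t$. Thus $\mathcal L$ holds.

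Apply Lemma 4.1, with $\Phi(X)$ indicating that player $j$ has listed at most $N$ edges by time $t$, including all of $X$. The average in that lemma is at most $(N/|I|)^u=O(n^{-\eta})^u$. So the event has probability $O(n^{-\eta\lambda T/2})$.

There are at most $n$ messages. For constant $T$ there are $O(n^2)$ linked sets of size $T$. A union bound with $T=\lceil8/(\eta\lambda)\rceil$ finishes the proof. ∎

## 5 Replacing the unexplored graph: Proving Lemma 3.5

### 5.1 Derivatives away from the roots are small

For $F\subseteq E(\Gamma)$, define
$$\partial_F\Pr\nolimits_\Gamma(v)=\sum_{F_0\subseteq F}(-1)^{|F_0|}\Pr\nolimits_{\Gamma-F_0}(v).$$
If $Y$ is a set of edges added to a graph $\Gamma_0$, Möbius inversion gives
$$\Pr\nolimits_{\Gamma_0+Y}(v)=\sum_{F\subseteq Y}\partial_F\Pr\nolimits_{\Gamma_0+F}(v). \tag{2}$$

**Lemma 5.1.** *Let $\Gamma$ be admissible, and let $F\subseteq E(\Gamma)$ satisfy $1\le|F|\le n^{1+\eta/4}$. At every step of the process,*
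$$\sum_{v:\ \text{no vertex of }F\text{ is a root of }v}\big|\partial_F\Pr\nolimits_\Gamma(v)\big|\le n^{-\theta|F|}.$$

*Proof.* Suppose the step is the bit step for time $t$, or one of the position steps that follow it.

For a view $v$, define $\phi_{j,v}(z'_j)$ as the product of two factors. The first is the indicator that $z'_j$ produces the lists of player $j$ in $v$. The second is the probability, given $z'_j$, that $y_j$ is consistent with the bits of $v$. Then
$$\Pr\nolimits_\Gamma(v)=\mathbb E_\pi\Big[\mathbf1\{\pi\text{ gives the roots their names in }v\}\prod_j\mathbb E\,\phi_{j,v}\Big],$$
where each inner expectation is over the first deletion stage.

Encode that stage by the variables $w_e$ of §2.3, with $w_e=1$ when $e$ survives. Taking the difference with respect to the presence of $e$ amounts to inserting the factor $w_e$ in the inner expectation. Put $a_{j,v}(X)=\mathbb E[\phi_{j,v}w_X]/\mathbb E\phi_{j,v}$, and let $F_j$ be the part of $F$ of color $j$. We get
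$$\partial_F\Pr\nolimits_\Gamma(v)=\mathbb E\Big[\mathbf1\{v\text{ occurs}\}\prod_ja_{j,v}(\pi F_j)\Big].$$
Choose $j$ with $|F_j|\ge|F|/K$. Bound the other factors using $|a_{i,v}(X)|\le\xi^{-|X|}$.

In a view at this step, all vertices of edges listed by time $t-1$ are roots. So if $v$ occurs and no vertex of $F$ is a root, every edge meeting $F_j$ is light at time $t-1$. Let $\mathcal L$ be the event of Lemma 4.1 for $F_j$ and time $t-1$. The sum in the statement is then at most
$$\xi^{-|F|}\ \mathbb E\big[\mathbf1_{\mathcal L}\,|a_{j,v}(\pi F_j)|\big], \tag{3}$$
where $v$ is now the view that occurs, and aborted runs contribute zero.

Let $L=n^{1+\eta/2}$. The probability that the view which occurs has $\mathbb E\phi_{j,v}<2^{-L}$ is at most $2^{O(n\log n)-L}$. Such runs contribute at most $n^{-|F|}$ to (3).

For the remaining runs we must handle the dependence on bit $t$. For $d\in\{0,1\}$, pretend that this bit equals $d$. Then $z'_j$ and $M_{t-1}$ determine player $j$'s lists, and hence determine a function $\phi$ and its coefficients $a$. Put $\Phi_d(X)=|a(X)|$ if $\mathbb E\phi\ge2^{-L}$. Put $\Phi_d=0$ otherwise, or if the pretended transcript is impossible for $z'_j$. Each $\Phi_d$ is determined by $(z_j,z'_j,M_{t-1})$, and on the remaining runs $|a_{j,v}|\le\Phi_0+\Phi_1$.

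Apply Lemma 4.1 to $F_j$ and each $\Phi_d$. The average there runs over at least $(|I|/u)^u$ sets. By Cauchy–Schwarz and Lemma 2.5 with $F_0=\pi(F_j\setminus J)$, it is at most
$$C^{|F|}(L/|I|)^{u/2}\le C^{|F|}n^{-\eta u/4}\le C^{|F|}n^{-2\theta|F|}.$$
The last step uses $u\ge\lambda|F|/(2K)$. There are at most $2^{|F|}$ choices of $J$. Hence (3) is at most $C^{|F|}n^{-2\theta|F|}+n^{-|F|}\le n^{-\theta|F|}$. ∎

### 5.2 Hybrids with the same counts

Let $\mathcal G=G^*\sqcup m\tilde G$. This graph does not depend on the view, and it has $O(n^2)$ edges.

For a view $v$ with roots $H$, let $\mathcal T_v$ be the following ordered set of edges of $\mathcal G$.

- First come the edges outside $B(H)$ in those reservoir components that contain a root.
- Then, for $i=1,\dots,m$ in turn, come the edges of the $i$-th copy of $G$ outside $B(H)$, followed by the edges of the $i$-th copy of $\tilde G$.

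For $W\subseteq\mathcal T_v$, form the *hybrid* $\Gamma_v(W)$ as follows. Start with $G^*$ and *toggle* the edges of $W$: delete those in $G^*$ and insert those in $m\tilde G$. Then restore the count vector to $s^*$ by deleting root-free reservoir components or adding new ones. By Fact 2.2, the number of components of each type to be deleted or added is uniquely determined. Put
$$f_v(W)=\Pr\nolimits_{\Gamma_v(W)}(v).$$

Let $D=\lceil n^{1+\eta/8}\rceil$. We only use sets $W$ consisting of a prefix of $\mathcal T_v$ and at most $D$ further edges. Toggling one edge changes $s$ by $O(1)$, and replacing a whole copy of $G$ by $\tilde G$ changes it by $O(\sigma)$. Also $|B(H)|=O(n)$. So for these $W$ the adjustment is $O(m\sigma+n+D)\le\mu/4$ components of each type. The hybrids we use therefore exist and are admissible.

At the two ends,
$$f_v(\emptyset)=\Pr\nolimits_{G^*}(v),\qquad f_v(\mathcal T_v)=\Pr\nolimits_{G^v}(v).$$

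Call a set of edges *separated* if no chain of at most $3R'$ edges in $\mathcal G$ contains two of them.

**Lemma 5.2.** *Let $U\subseteq\mathcal T_v\setminus W$ be nonempty and separated, where $W$ and $W\cup U$ are of the form above. Then $\nabla_Uf_v(W)$ is a signed sum of at most $C^{|U|}$ terms $\partial_F\Pr_\Gamma(v)$. In each term, $\Gamma$ is admissible, no vertex of $F$ is a root, and*
$$R|U|\le|F|\le C|U|.$$
*The pairs $(\Gamma,F)$ are determined by $U$, $W$ and the choice of reservoir components to delete.*

*Proof.* No connected graph with at most $R'$ edges contains two edges of $U$. So toggling $e\in U$ changes $s$ by a bounded vector that does not depend on the other toggles in $U$. It is compensated by deleting a bounded set $X^0_e$ of root-free reservoir components and adding a bounded set $X^1_e$. Choose these sets to be disjoint for different $e$.

Let $Y_e$ consist of the edges of $\Gamma_v(W)+e$ that lie in a chain of at most $R+1$ edges beginning with $e$. These sets are vertex-disjoint for different $e$. They contain no root, because $e\notin B(H)$.

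Let $Y_e^0$ be $Y_e\cup X^0_e$ with $e$ in its state before the toggle. Let $Y_e^1$ be $Y_e\cup X_e^1$ with $e$ in its state after the toggle. Let $\Gamma_0$ be $\Gamma_v(W)$ with the edges of all the $Y^0_e$ removed. Each hybrid appearing in $\nabla_Uf_v(W)$ is obtained by adding to $\Gamma_0$ one of $Y_e^0$ and $Y_e^1$ for every $e\in U$. By (2),
$$\nabla_Uf_v(W)=\sum_{(F_e)_{e\in U}}\Big(\prod_{e\in U}\mathrm{sgn}(F_e)\Big)\ \partial_F\Pr\nolimits_{\Gamma_0+F}(v),\qquad F=\bigcup_eF_e. \tag{4}$$
Here $F_e$ ranges over the subsets of $Y^1_e$ with sign $+1$, and over the subsets of $Y^0_e$ with sign $-1$.

Let $Z_e$ be the set of vertices of $Y_e$ that lie on edges of $\Gamma_0$. The other vertices of $Y^0_e$ and $Y^1_e$ are not roots and lie on no edge of $\Gamma_0$. So the derivative in (4) depends on $F_e$ only through its $Z_e$-type.

We claim that $Y^0_e$ and $Y^1_e$ contain equally many copies of each one-piece $Z_e$-type with at most $R$ edges. A connected set of at most $R$ edges containing $e$ avoids $Z_e$, since every edge meeting it lies in $Y_e$. So the pieces that touch $Z_e$ are the same in $Y^0_e$ and $Y^1_e$. For a type that does not touch $Z_e$, the difference between the two counts equals the change in the corresponding entry of $s$. This change is zero by the choice of $X^0_e$ and $X^1_e$, and the claim follows.

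By Lemma 2.3, the terms of (4) with $|F_e|\le R$ cancel, for each $e$ in turn. The remaining terms have the stated form. ∎

### 5.3 Summing the hybrids

*Proof of Lemma 3.5.* For each nonempty $U\subseteq E(\mathcal G)$, fix a maximal separated subset $U'$, chosen independently of the view. Every edge of $U$ is within bounded distance of $U'$. Therefore $|U|\le C_1|U'|$ for a constant $C_1$, and at most $(Cn^2)^h$ sets $U$ have $|U'|=h$.

Write
$$\nabla_Uf_v(W)=\sum_{W'\subseteq U\setminus U'}\pm\nabla_{U'}f_v(W\cup W').$$
By Lemma 5.2, for $|U|\le D$ this is a signed sum of at most $C^{|U'|}$ derivatives. Each has order between $R|U'|$ and $CD\le n^{1+\eta/4}$. Recall also that $\theta R\ge10$.

Apply Lemma 2.4 to $f_v$. We bound its two sums separately.

**Terms with $|U|<D$.** These are evaluated at $W=\emptyset$. For fixed $U$, the pairs $(\Gamma,F)$ depend on $v$ only because the deleted reservoir components must avoid its roots.

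To remove this dependence, choose those components at random. For each type, take a uniform list of $C|U|$ distinct reservoir components containing no edge of $U$, and use it for all deletions. A view has only $O(n)=o(\mu)$ roots. So for each fixed $v$, the lists avoid the roots with probability at least $C^{-|U|}$. Whenever they do, they give a valid expansion of $\nabla_Uf_v(\emptyset)$.

For fixed lists, the pairs $(\Gamma,F)$ are the same for all views, and Lemma 5.1 bounds the sum over $v$. Averaging over the lists gives
$$\sum_{v:\ U\subseteq\mathcal T_v}|\nabla_Uf_v(\emptyset)|\le C^{|U'|}n^{-10|U'|}.$$
Summing over $U$ gives at most $\sum_{h\ge1}(Cn^{-8})^h\le n^{-7}$.

**Terms with $|U|=D$.** These are evaluated at prefixes that depend on the view, so we treat each view separately. Lemma 5.1 also bounds each single term of its sum. Hence
$$|\nabla_Uf_v(\mathcal T_{v,<\min U})|\le C^{|U'|}n^{-10|U'|}.$$
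Now $|U'|\ge D/C_1$, so the sum over $U$ is at most
$$\sum_{h\ge D/C_1}(Cn^{-8})^h\le n^{-7D/C_1}.$$
There are $2^{O(n\log n)}$ views, and $D\ge n^{1+\eta/8}$. The total over all views is therefore smaller than $n^{-7}$.

Adding the two bounds proves the lemma. ∎

## 6 Conclusions and future directions

**Other problems.** The value of a CSP entered the proof only in Lemma 3.2, through three properties:

1. It is unaffected by renaming variables or adding unused ones.
2. It is unaffected by taking disjoint copies.
3. It changes by $O(\delta)$ when a $\delta$ fraction of the constraints is added or deleted.

After rescaling $\epsilon$, Theorem 1.1 holds for any quantity with these properties. Examples are the value of an ordering CSP, and the size of a minimum vertex cover or maximum matching divided by the number of edges.

**Limitations.** The theorem identifies the streaming exponent with the query exponent, but it does not compute either. It says nothing once $pS\ge n$. It loses a constant factor in the number of passes, so it does not separate one pass from two. It also loses $\epsilon$ in the thresholds, so it does not preserve perfect completeness.

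The factor $n^\eta$ in the instance size is what makes the reservoir much larger than the transcript in Lemma 5.1.

**Open Problem 1.** Can the instance size in Theorem 1.1 be reduced to $O(n)$?

Our stream is sorted by color, which guarantees that each player holds a matching.

**Open Problem 2.** Does Theorem 1.1 hold for multi-pass algorithms on randomly ordered streams?

Finally, Corollary 1.2 reduces the remaining multi-pass questions about exponents on bounded-degree instances to questions about queries, such as those raised in [BOT02, Fei25]. The most basic one is the following.

**Open Problem 3.** Determine $\mathsf q(\beta,\gamma)$ for Max-Cut with $n^{o(1)}$ rounds.

## References

[ABF26] A. Azarmehr, S. Behnezhad, S. Ferrante. Single-pass streaming CSPs via two-tier sampling. arXiv:2604.01575.

[BOT02] A. Bogdanov, K. Obata, L. Trevisan. A lower bound for testing 3-colorability in bounded-degree graphs. FOCS 2002.

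[CGSV24] C.-N. Chou, A. Golovnev, M. Sudan, S. Velusamy. Sketching approximability of all finite CSPs. J. ACM, 2024.

[CKK+18] A. Chiplunkar, M. Kapralov, S. Khanna, A. Mousavifar, Y. Peres. Testing graph clusterability: algorithms and lower bounds. FOCS 2018.

[Fei25] Y. Fei. Unbounded-width CSPs are untestable in a sublinear number of queries. arXiv:2510.27012.

[FMW25a] Y. Fei, D. Minzer, S. Wang. Multi-pass streaming lower bounds for approximating Max-Cut. FOCS 2025.

[FMW25b] Y. Fei, D. Minzer, S. Wang. A dichotomy theorem for multi-pass streaming CSPs. STOC 2026.

[FMW26] Y. Fei, D. Minzer, S. Wang. Near-optimal space lower bounds for streaming CSPs. arXiv:2604.01400.

[FR26] Y. Fei, R. Rubinfeld. Testing bipartiteness in logarithmic rounds. arXiv:2606.13583.

[GKK+08] D. Gavinsky, J. Kempe, I. Kerenidis, R. Raz, R. de Wolf. Exponential separation for one-way quantum communication complexity, with applications to cryptography. SIAM J. Comput., 2008.

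[GPW17] M. Göös, T. Pitassi, T. Watson. Query-to-communication lifting for BPP. FOCS 2017.

[GR02] O. Goldreich, D. Ron. Property testing in bounded degree graphs. Algorithmica, 2002.

[KK19] M. Kapralov, D. Krachun. An optimal space lower bound for approximating MAX-CUT. STOC 2019.

[KKS15] M. Kapralov, S. Khanna, M. Sudan. Streaming lower bounds for approximating MAX-CUT. SODA 2015.

[Koc81] W. Kocay. An extension of Kelly's lemma to spanning subgraphs. Congr. Numer., 1981.

[OD14] R. O'Donnell. *Analysis of Boolean Functions.* Cambridge University Press, 2014.

[PR17] V. Patel, G. Regts. Deterministic polynomial-time approximation algorithms for partition functions and graph polynomials. SIAM J. Comput., 2017.

[RM99] R. Raz, P. McKenzie. Separation of the monotone NC hierarchy. Combinatorica, 1999.

[Sin22] N. Singer. *On streaming approximation algorithms for constraint satisfaction problems.* Undergraduate thesis, Harvard University, 2022.

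[STV26] N. Singer, M. Tulsiani, S. Velusamy. Optimal single-pass streaming lower bounds for approximating CSPs. arXiv:2604.08731.

[Yos11] Y. Yoshida. Optimal constant-time approximation algorithms and (unconditional) inapproximability results for every bounded-degree CSP. STOC 2011.
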